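\documentclass[reqno]{amsart}
\usepackage{amssymb,esint,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Navier--Stokes equations with dissipative slip]{Partial regularity for the Navier--Stokes equations near a curved boundary under arbitrary dissipative slip laws}
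\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional Navier--Stokes equations near an impermeable $C^1$ boundary. We prove that the Caffarelli--Kohn--Nirenberg theorem and the Escauriaza--Seregin--\v{S}ver\'ak criterion hold up to the boundary with no tangential boundary condition other than the local energy inequality. They therefore apply, with the same constants, to measurable and unbounded time-dependent slip tensors, threshold slip, nonlinear friction, and arbitrary mixtures of slip and no-slip. Near a regular boundary point the velocity lies in the subcritical Serrin class $L_\infty^tL_4^x$, and an example shows that it need not be bounded. We also construct global solutions of this kind for every convex friction potential. The main ingredient is a local Stokes estimate that is uniform over all dissipative wall laws.
\end{abstract}

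\maketitle

\section{Introduction}

We study the boundary regularity of weak solutions to
\begin{equation}\label{eq:NS}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\qquad \Div u=0\qquad\text{in }(S,T)\times\Omega,
\end{equation}
where $\Omega$ is a domain in $\R^3$ with outer normal $n$. The wall is impermeable, and a wall law relates the tangential stress to the slip velocity:
\begin{equation}\label{eq:law}
u\cdot n=0,\qquad [2\DD(u)n+\sigma(t,x,u)]_{\mathrm{tan}}=0\qquad\text{on }\partial\Omega.
\end{equation}
Here $\DD(u)$ is the symmetric part of $\nabla u$. The choice $\sigma=\mathcal A(t,x)u$ gives the generalized Navier condition with slip tensor $\mathcal A$. Other standard choices are threshold slip \cite{F94} and power laws. The no-slip condition corresponds to infinite friction, which may be imposed on only part of the wall. All these laws are dissipative up to a lower-order term: for some $K\ge0$,
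\begin{equation}\label{eq:diss}
\sigma(t,x,u)\cdot u\ge -K|u|^2 .
\end{equation}

Two theorems are central to the interior theory. Caffarelli--Kohn--Nirenberg \cite{CKN} proved that the singular set of a suitable weak solution has zero one-dimensional parabolic Hausdorff measure. Escauriaza--Seregin--\v{S}ver\'ak \cite{ESS} proved that solutions bounded in $L_3$ are regular. Under the no-slip condition, the first theorem was extended to flat boundaries by Seregin \cite{S02} and to $C^2$ boundaries by Seregin--Shilkin--Solonnikov \cite{SSS}. For some rougher no-slip walls, Breit \cite{B} and Wang \cite{W26} obtained partial regularity with dimension $5/3$. The second theorem was extended to no-slip walls by Seregin \cite{S05} and Mikhailov--Shilkin \cite{MS}.

For slip conditions, weak solutions with integrable pressure were constructed in \cite{BMR}, and the local linear theory is recent. Dong--Kim--Phan \cite{DKP} treated perfect slip on a flat wall. Dong--Kwon \cite{DK} proved local estimates near a $C^{2,1}$ boundary when $\mathcal A$ has two bounded derivatives in $x$ and one in $t$. They removed the pressure from the estimate when $\mathcal A$ is the shape operator. Chen--Liang--Tsai \cite{CLT} lowered the regularity required of the solution and studied the smoothness of Navier--Stokes flows at bounded boundary points.

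Each of these regularity results rests on Stokes estimates for one particular boundary condition, with constants that depend on it. A measurable unbounded slip tensor, or a pattern of slip and no-slip patches, does not simplify under rescaling. For such laws we know of no local estimate beyond the energy class. This raises the question of how much of the boundary regularity theory depends on the wall law at all.

We show that, in a subcritical Serrin class, the main results do not depend on it. Assume only that $\partial\Omega$ is $C^1$, that $u\cdot n=0$, and that the local energy inequality holds up to the boundary. We prove $\eps$-regularity with absolute constants (Theorem \ref{thm:A}), partial regularity with dimension one (Theorem \ref{thm:B}), and the $L_3$ criterion (Theorem \ref{thm:C}). Solutions to which these results apply exist for every convex friction potential (Theorem \ref{thm:D}). Regularity at the wall has to be measured by integrability, because a positive definite slip tensor can make a steady flow unbounded (Proposition \ref{prop:ex}).

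\subsubsection*{Outline of the proofs}
The main step concerns the Stokes equations near a flat wall. We localize Ukai's variable \cite{U}, which turns the problem into a heat equation for a field $V$ with two components. Up to a controlled error, the wall stress is $\partial_3V-\cN V$, where $\cN$ has the symbol $\xi\otimes\xi/|\xi|$. Dissipativity gives the stress a sign when it is tested with $|V|^3V$, so only $\cN$ can increase the $L_5$ norm of $V$. We write $|\nabla'|+2\cN$ as the Dirichlet-to-Neumann map of a Lam\'e-type system and show that this system is $L_5$-dissipative. The computation follows the one of Cialdea--Maz'ya \cite{CM} for planar elasticity. What remains is absorbed by the heat equation, and we obtain an $L_\infty^tL_5^x$ estimate for every dissipative law (Theorem \ref{thm:lin}).

We pass to the nonlinear problem and to curved walls by compactness, as in Lin \cite{L}. The usual decay estimate for the pressure is not available, because the friction may change abruptly in time. We replace the pressure by slightly more than half a time derivative of $u$ in a negative norm. This quantity decays under rescaling for any wall law, and it suffices to define the pressure term in the energy inequality. That term is defined by mollification, as in \cite{CLM}, and our splitting of $u$ is related to the local pressure of Wolf \cite{Wo}. Finally, we iterate a decay estimate that is averaged along the wall, which gives a Lebesgue bound rather than only a Morrey bound.

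\subsubsection*{Organization}
Section \ref{sec:main} contains the notation and the main results. Section \ref{sec:pre} treats time regularity, the pressure term, and compactness. The linear estimate is proved in Section \ref{sec:lin}. Theorem \ref{thm:A} is proved in Section \ref{sec:A}, Theorems \ref{thm:B} and \ref{thm:C} in Section \ref{sec:BC}, and Theorem \ref{thm:D} in Section \ref{sec:D}. The unbounded solution is constructed in Appendix \ref{sec:ex}.

\section{Notation and main results}\label{sec:main}

\subsection{Notation}
The letter $N$ denotes a constant, which is absolute unless its parameters are displayed. We write $x=(x',x_3)$, and primes refer to the first two variables or components. For $z_0=(t_0,x_0)$ let
\[
Q_r(z_0)=(t_0-r^2,t_0)\times B_r(x_0),\qquad \hB_r(x_0)=\Omega\cap B_r(x_0),\qquad \hQ_r(z_0)=(t_0-r^2,t_0)\times\hB_r(x_0).
\]
The center is omitted when it is the origin, and $Q_r^+=Q_r\cap\{x_3>0\}$. We write $L_{m,q}$ for $L_m$ in time with values in $L_q$. Similarly, $H^aH^b$ is the Sobolev space $H^a$ in time with values in $H^b$, and $L_2H^b=H^0H^b$. Sobolev spaces on intervals and half-spaces are spaces of restrictions. The space $W^{-1}_{3/2}(G)$ is the dual of $\mathring W^1_3(G)$, normed by $\|\nabla\varphi\|_{L_3}$. We put $\delta_hu(t)=u(t+h)-u(t)$ and fix
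\[
s=\tfrac25,\qquad \gamma=\tfrac{51}{100},\qquad \beta=\tfrac{101}{200},\qquad \nu=1-\beta/\gamma=\tfrac1{102}.
\]
We use the scale-invariant quantities
\begin{gather*}
E(z_0,r)=r^{-1/2}\|u\|_{L_{\infty,2}(\hQ_r(z_0))},\qquad D(z_0,r)=r^{-1/2}\|\nabla u\|_{L_2(\hQ_r(z_0))},\\
Y(z_0,r)=r^{2\gamma-3}\sup_{0<h<r^2}h^{-\gamma}\|\delta_hu\|_{L_2(t_0-r^2,\,t_0-h;\,W^{-1}_{3/2}(\hB_r(x_0)))},\\
Z(z_0,r)=r^{-3/2}\|u\|_{L_2(\hQ_r(z_0))},\qquad X=E+D+Y.
\end{gather*}
We drop $z_0$ when it is the origin, and then also $r$ when $r=1$. Note that $Z\le X$ and
\begin{equation}\label{eq:mono}
X(z,r)\le (R/r)^2X(z_0,R)\qquad\text{if }Q_r(z)\subset Q_R(z_0).
\end{equation}

\subsection{Main results}

\begin{assumption}[$\delta$]\label{ass}
Either $B_R(x_0)\subset\Omega$, or $x_0\in\partial\Omega$ and, in some Cartesian coordinates centered at $x_0$,
\[
\Omega\cap B_R=\{x\in B_R:x_3>\zeta(x')\},\qquad \zeta(0)=0,\qquad \|\nabla\zeta\|_{L_\infty(\R^2)}\le\delta .
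\]
\end{assumption}

We speak of interior and boundary balls accordingly. A ball is \emph{admissible} if it satisfies Assumption \ref{ass} $(\delta_0)$, where $\delta_0\le1/100$ is an absolute constant fixed in Section \ref{sec:pre}. If $\partial\Omega$ is $C^1$, then for any $\delta>0$ all small balls centered at a given point of $\overline\Omega$ satisfy Assumption \ref{ass} $(\delta)$.

For a test function $\phi$, which need not vanish on $\partial\Omega$, and a drift $b$, set
\begin{equation}\label{eq:defect}
\cD(u,b;\phi)=\iint_\Omega\Big[\frac{|u|^2}2(\partial_t\phi+b\cdot\nabla\phi)-2\DD(u):\nabla(\phi u)\Big]dx\,dt+\langle p,u\cdot\nabla\phi\rangle .
\end{equation}
The last term is $\lim_{\eps\to0}\iint p^\eps u^\eps\cdot\nabla\phi$, where $\eps$ denotes mollification in time. The limit exists by Lemma \ref{lem:pair} and a partition of unity. It is the ordinary integral if $p\in L_{3/2}$.

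\begin{definition}\label{def}
Let $B_R(x_0)$ be admissible and $K\ge0$. We call $u$ a \emph{suitable weak solution} in $\hQ_R(z_0)$ if $X(z_0,R)<\infty$, \eqref{eq:NS} holds for some distribution $p$, $u\cdot n=0$ on $\partial\Omega\cap B_R(x_0)$, and
\begin{equation}\label{eq:LEI}
\cD(u,u;\phi)\ge-K\iint_{\partial\Omega}\phi|u|^2\qquad\text{for all }0\le\phi\in C_0^\infty(Q_R(z_0)).
\end{equation}
We call $u$ suitable in $(0,T)\times\Omega$ if this holds whenever $B_R(x_0)$ is admissible and $R^2<t_0\le T$.
\end{definition}

For a smooth solution, integration by parts gives
\begin{equation}\label{eq:smooth}
\cD(u,u;\phi)=-\iint_{\partial\Omega}\phi\,2\DD(u)n\cdot u .
\end{equation}
Thus \eqref{eq:LEI} is the weak form of \eqref{eq:law} and \eqref{eq:diss}. No other trace of the wall law appears in Definition \ref{def}.

\begin{theorem}\label{thm:A}
There are absolute constants $\eps_0,N>0$ with the following property. Let $B_R(x_0)$ satisfy Assumption \ref{ass} $(\eps_0)$, and let $u$ be a suitable weak solution in $\hQ_R(z_0)$ with $KR\le\eps_0$ and $X(z_0,R)\le\eps_0$. For an interior ball, $|u|\le NR^{-1}X(z_0,R)$ in $Q_{R/4}(z_0)$. For a boundary ball,
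\[
R^{1/4}\|u\|_{L_{\infty,4}(\hQ_{R/10}(z_0))}+R^{1/3}\big\|\operatorname{dist}(\cdot,\partial\Omega)^{2/3}u\big\|_{L_\infty(\hQ_{R/10}(z_0))}\le NX(z_0,R).
\]
\end{theorem}

We call an interior point \emph{regular} if $u$ is bounded near it. We call a boundary point \emph{regular} if $u\in L_{\infty,4}$ near it. All other points are \emph{singular}.

\begin{theorem}\label{thm:B}
Let $\partial\Omega$ be $C^1$ and let $u$ be a suitable weak solution, with any $K$. There is an absolute constant $\eps_1>0$ such that $z_0$ is regular whenever
\[
\limsup_{r\to0}\frac1r\int_{t_0-r^2}^{t_0+r^2}\int_{\hB_r(x_0)}|\nabla u|^2\,dx\,dt<\eps_1^2 .
\]
The singular set, including its boundary points, is relatively closed and has zero one-dimensional parabolic Hausdorff measure.
\end{theorem}

\begin{theorem}\label{thm:C}
Let $\partial\Omega$ be $C^1$ and $x_0\in\partial\Omega$. If $u\in L_{\infty,3}(\hQ_R(z_0))$ is a suitable weak solution in $\hQ_R(z_0)$, with any $K$, then $u\in L_{\infty,4}(\hQ_r(z_0))$ for some $r>0$.
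\end{theorem}

To state the existence result, let $\mathbb V=\{v\in H^1(\Omega):\Div v=0,\ v\cdot n=0\}$ and let $\mathbb H$ be its closure in $L_2$. A \emph{friction potential} is a Borel function $j:(0,T)\times\partial\Omega\times\R^3\to[0,\infty]$ that is convex and lower semicontinuous in the last variable and satisfies $j(t,x,0)=0$. The wall law is $\sigma\in\partial j(t,x,u)$.

\begin{theorem}\label{thm:D}
Let $\Omega$ be a bounded $C^1$ domain, $T<\infty$, $u_0\in\mathbb H$, and let $j$ be a friction potential. There is a suitable weak solution $u\in L_{\infty,2}\cap L_2(0,T;\mathbb V)$ in $(0,T)\times\Omega$, with $K=0$, such that $\iint_{\partial\Omega}j(u)<\infty$ and, for all $\varphi\in C^1([0,T];\mathbb V)$,
\begin{multline}\label{eq:VI}
\int_0^T\!\!\int_\Omega\big[\partial_t\varphi\cdot(\varphi-u)+2\DD(u):\DD(\varphi-u)+(u\cdot\nabla u)\cdot\varphi\big]\\
+\int_0^T\!\!\int_{\partial\Omega}\big[j(\varphi)-j(u)\big]\ge-\tfrac12\|\varphi(0)-u_0\|_{L_2}^2 .
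\end{multline}
\end{theorem}

\begin{proposition}\label{prop:ex}
For every small $\eps>0$ there is a steady suitable weak solution, with $K=0$, in a half-ball centered at the origin, such that $|u(x)|\ge\frac12|x|^{-\eps}$. It satisfies \eqref{eq:law} on the flat boundary with $\sigma=\mathcal A(x)u$, where $\mathcal A$ is symmetric, positive definite, and $|\mathcal A(x)|\le N\eps/|x|$.
\end{proposition}

\begin{remark}\leavevmode
\begin{enumerate}
\item Theorem \ref{thm:D} covers $j=\frac12\xi\cdot\mathcal A(t,x)\xi$ for any Borel symmetric $\mathcal A\ge0$. It also covers threshold slip $j=k(t,x)|\xi|$, power laws, and no-slip on any Borel subset of $(0,T)\times\partial\Omega$. Theorems \ref{thm:A}--\ref{thm:C} need neither convexity of the law nor symmetry of $\mathcal A$. The bounded tensors of \cite{DK} satisfy \eqref{eq:diss} with $K=\|\mathcal A\|_{L_\infty}$.
\item The quantity $Y$ takes the place of the pressure. If $p\in L_{3/2}$, then $\partial_tu\in L_{3/2}(W^{-1}_{3/2})$ and $Y\le N(D+\|u\|_{L_3}^2+\|p\|_{L_{3/2}})$. So the classical suitable weak solutions under the no-slip condition satisfy Definition \ref{def}.
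\item The solution in Proposition \ref{prop:ex} is unbounded along a time interval, which has parabolic dimension two. Theorem \ref{thm:B} therefore fails in this generality if boundary regularity is defined by boundedness. For the no-slip condition on smooth walls, the results cited above give H\"older continuity, which is stronger than our conclusion. We do not know the best exponent that can replace $4$.
\end{enumerate}
\end{remark}

\section{Preliminaries}\label{sec:pre}

In this section $B_1$ is admissible and $G=\hB_1$. Both $G$ and $\hB_{3/4}$ are star-shaped with respect to $B_{1/8}(c)$, where $c=e_3/2$. Hence they are uniformly Lipschitz, and the Sobolev, Poincar\'e, Korn, trace and extension inequalities hold with absolute constants. We use two further facts.
\begin{itemize}
\item[(F1)] Let $\PP$ be the Helmholtz projection of a bounded Lipschitz domain $G$. Then $\varphi\mapsto1_G\PP(\varphi|_G)$ is bounded on $H^s(\R^3)$, with a norm that depends only on the Lipschitz character of $G$; see \cite{FMM,MM}. This uses $s<1/2$.
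\item[(F2)] The Bogovski\u{\i} operator $\mathcal B$ associated with $B_{1/8}(c)$ is a pseudodifferential operator of order $-1$. It preserves the property of being supported in the closure of a domain that is star-shaped with respect to this ball, and $\Div\mathcal Bf=f$ if $\int f=0$; see \cite{CMc}.
\end{itemize}

We say that $u$ is a \emph{solution with drift} $b\in L_{4,3}(\hQ_1)$ if $X<\infty$, both $u$ and $b$ are divergence-free with zero normal component on $\partial\Omega\cap B_1$, and
\[
\partial_tu+b\cdot\nabla u-\Delta u+\nabla p=0\qquad\text{in }\hQ_1 .
\]
Put $\cX=X+\|b\|_{L_{4,3}}D$. Fix $\chi_*\in C_0^\infty(B_{7/8})$ equal to one on $B_{3/4}$, and put $\bar u=\chi_*1_\Omega u$. Functions on $G$ are extended by zero when they are measured in $H^{-s}(\R^3)$.

\subsection{Time regularity and the pressure term}

\begin{lemma}\label{lem:time}
A solution with drift satisfies
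\begin{align}
\|\delta_h\bar u\|_{L_2H^{-s}}&\le N\min\{h^\gamma\cX,Z\},\qquad \|\bar u\|_{H^\beta H^{-s}}\le NZ^\nu\cX^{1-\nu},\label{eq:ubar}\\
Y(r)&\le Nr^{23/25}Y+N(r)Z^\nu\cX^{1-\nu}\qquad\text{for }0<r\le\tfrac12.\label{eq:Ydecay}
\end{align}
\end{lemma}

\begin{proof}
We write $u=\PP u+\nabla\pi$ in $G$ and treat the two parts separately.

\emph{Step 1.} Let $\|w\|_*$ be the supremum of $\int w\cdot\varphi$ over divergence-free $\varphi\in C_0^\infty(G)$ with $\|\nabla\varphi\|_{L_2}\le1$. We claim that
\begin{equation}\label{eq:interp}
\|\PP w\|_{H^{-s}}\le N\|w\|_*^{7/10}\|w\|_{H^1(G)}^{3/10}.
\end{equation}
For $0<\eps\le1/2$, let $S\psi$ be the mollification at scale $\eps/16$ of $\psi(c+(\cdot-c)/(1-\eps))$. If $\psi$ is supported in $\overline G$, then $S\psi\in C_0^\infty(G)$, and $S\psi$ is divergence-free if $\psi$ is. For such $\psi$,
\[
\|\nabla S\psi\|_{L_2}\le N\eps^{s-1}\|\psi\|_{H^s},\quad \|(I-S)\psi\|_{L_2}\le N\eps^s\|\psi\|_{H^s},\quad \|(I-S)\psi\|_{H^{-1}}\le N\eps\|\psi\|_{L_2}.
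\]
Given $\varphi\in H^s(\R^3)$, the field $\psi=1_G\PP\varphi$ is divergence-free in $\R^3$. Write $\psi=S(2I-S)\psi+(I-S)^2\psi$ and extend $w$ to $H^1(\R^3)$. By (F1),
\[
\Big|\int_G\PP w\cdot\varphi\Big|=\Big|\int_Gw\cdot\psi\Big|\le N\big(\eps^{s-1}\|w\|_*+\eps^{1+s}\|w\|_{H^1}\big)\|\varphi\|_{H^s}.
\]
Since $\|w\|_*\le N\|w\|_{H^1}$, we may optimize in $\eps$ to get \eqref{eq:interp}.

The equation gives $\|\delta_hu(t)\|_*\le N\int_t^{t+h}(1+\|b\|_{L_3})\|\nabla u\|_{L_2}$. The integrand has $L_{4/3}$ norm at most $N\cX$. By Young's convolution inequality, the $L_2$ norm in $t$ of $\|\delta_hu\|_*$ is at most $Nh^{3/4}\cX$. Hence \eqref{eq:interp} yields
\begin{equation}\label{eq:Pu}
\|\delta_h\PP u\|_{L_2H^{-s}}\le N\min\{h^{21/40}\cX,Z\}\le Nh^\gamma Z^\nu\cX^{1-\nu}.
\end{equation}

\emph{Step 2.} The function $\pi$, and likewise $\delta_h\pi$, satisfies $\int_G\nabla\pi\cdot\nabla\psi=0$ for all $\psi\in C_0^\infty(B_1)$. Flatten the boundary by $x\mapsto(x',x_3-\zeta(x'))$ and reflect evenly. This gives a divergence form equation whose coefficients are within $N\delta_0$ of the identity. We fix $\delta_0$ so small that Meyers' estimate \cite{M} holds with exponent $30$. Together with local boundedness and (F2), it gives
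\[
\|\nabla\pi\|_{L_{30}(\hB_{7/8})}\le N\inf_{a\in\R}\|\pi-a\|_{L_{3/2}(G)}\le N\|\nabla\pi\|_{W^{-1}_{3/2}(G)} .
\]
By \eqref{eq:Pu} and H\"older's inequality, it follows that for $r\le7/8$,
\begin{equation}\label{eq:grad}
\|\delta_h\nabla\pi\|_{L_2((-1,-h)\times\hB_r)}\le Nr^{7/5}h^\gamma\big(Y+Z^\nu\cX^{1-\nu}\big).
\end{equation}

The first bound in \eqref{eq:ubar} follows from \eqref{eq:Pu} and \eqref{eq:grad}. The second follows by integrating the square of the first against $h^{-1-2\beta}dh$. Finally, $\|w\|_{W^{-1}_{3/2}(\hB_r)}\le Nr^{3/2}\|w\|_{L_2(\hB_r)}$ and $2\gamma-3+\frac32+\frac75=\frac{23}{25}$. So \eqref{eq:Ydecay} follows from the same two estimates.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $u$ be a solution with drift $b$, let $\phi\in C_0^\infty((-1,0)\times B_{3/4})$, and put $\Psi=\mathcal B(\bar u\cdot\nabla\phi)$. Then
\begin{equation}\label{eq:pair}
\langle p,u\cdot\nabla\phi\rangle=\langle\partial_t\bar u,\Psi\rangle+\iint\big[(b\cdot\nabla u)\cdot\Psi+\nabla u:\nabla\Psi\big].
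\end{equation}
The first term on the right is the duality between $H^{\beta-1}H^{-s}$ and $H^{1-\beta}H^s$.
\end{lemma}

\begin{proof}
Since $\nabla p^\eps(t)\in H^{-1}(G)$, we have $p^\eps(t)\in L_2(G)$. By impermeability, $u^\eps\cdot\nabla\phi$ has mean zero. It is therefore the divergence of $\mathcal B(\bar u^\eps\cdot\nabla\phi)\in H^1_0(\hB_{3/4})$. Test the mollified equation with this field and let $\eps\to0$. By (F2) and \eqref{eq:ubar}, the field converges to $\Psi$ in $L_4(H^1)$ and in $H^\beta H^{1-s}\subset H^{1-\beta}H^s$. Moreover, $\partial_t\bar u^\eps$ converges in $H^{\beta-1}H^{-s}$ and $(b\cdot\nabla u)^\eps$ converges in $L_{4/3,6/5}$, locally in time. This proves \eqref{eq:pair}.
\end{proof}

\subsection{A contraction estimate and compactness}

\begin{lemma}\label{lem:contr}
There is an absolute constant $\kappa\in(0,1/2)$ with the following property. If $u$ is a suitable weak solution in $\hQ_1$, $K\le1$, and $\min\{D,\|u\|_{L_{4,3}(\hQ_1)}\}\le M$, then
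\[
X(\kappa)\le\kappa^{9/10}X+N(M)Z .
\]
\end{lemma}

\begin{proof}
Here $b=u$ and $\|u\|_{L_{4,3}}\le NX$, so $\cX\le N(M)X$. In \eqref{eq:LEI} take $\phi=\eta(t)\psi^2$. The function $\psi\in C_0^\infty((-1,0]\times B_{3/4})$ equals one on $Q_{1/2}$, and $\eta$ is smooth, nonincreasing, $[0,1]$-valued, and zero near $t=0$. We estimate the terms using \eqref{eq:pair}.

Since $1-\beta<1/2$, indicators of half-lines are uniformly bounded multipliers on $H^{1-\beta}(\R)$. The function $\eta$ is an average of such indicators. Thus \eqref{eq:ubar} gives $|\langle\partial_t\bar u,\Psi\rangle|\le NZ^{2\nu}\cX^{2-2\nu}$.

Next, $\iint|u|^2u\cdot\nabla\phi=-\iint\nabla|u|^2\cdot\Psi$ and $\|\Psi\|_{L_6}\le N\|u\|_{L_2}$ at each time. So both cubic terms are bounded by
\[
N\|u\|_{L_{4,3}}D\|u\|_{L_{4,2}}\le N\cX^{3/2}Z^{1/2}.
\]
The remaining error terms, including the boundary integral, are at most $NZX$. Taking the supremum over $\eta$ and using Korn's inequality, we get $E(1/2)+D(1/2)\le NZ^\nu\cX^{1-\nu}$. With \eqref{eq:Ydecay},
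\[
X(\kappa)\le N\kappa^{23/25}X+N(\kappa,M)Z^\nu X^{1-\nu}.
\]
Fix $\kappa$ with $N\kappa^{23/25}\le\frac12\kappa^{9/10}$ and apply Young's inequality.
\end{proof}

If the rescaled hypotheses of Lemma \ref{lem:contr} hold at $z$ for the radii $\kappa^ir$, $0\le i<l$, then iteration gives
\begin{equation}\label{eq:iter}
X(z,\kappa^lr)\le\kappa^{9l/10}X(z,r)+N(M)\sum_{i<l}\kappa^{9(l-i)/10}Z(z,\kappa^ir).
\end{equation}

\begin{lemma}\label{lem:cpt}
Let $B_1$ be admissible for $\Omega_k$. Assume that either $\Omega_k=\Omega$ for all $k$, or the Lipschitz constants of the graphs tend to zero and $\Omega=\R^3_+$. Let $u_k$ be solutions with drifts $b_k$, with $X(u_k)$ and $\|b_k\|_{L_{4,3}}$ bounded, and extend these fields by zero. Then a subsequence of $u_k$ converges in $L_3(Q_1)$ to some $u$ with $X(u)\le\liminf X(u_k)$. If also $b_k\to b$ in $L_3(Q_1)$, then $u$ is a solution with drift $b$, and
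\[
\cD(u,b;\phi)\ge\limsup\cD(u_k,b_k;\phi)\qquad\text{for }0\le\phi\in C_0^\infty((-1,0)\times B_{3/4}).
\]
\end{lemma}

\begin{proof}
The bounds on $D$ and $Y$ give compactness in $L_2$ away from the boundary \cite{Si}. The uniform $L_{10/3}$ bound then gives compactness in $L_3(Q_1)$. Also $1_{\Omega_k}\nabla u_k\rightharpoonup1_\Omega\nabla u$ in $L_2$, and $E,D,Y$ are lower semicontinuous. The equation passes to the limit. So does impermeability, since it says that $\Div(1_{\Omega_k}u_k)=0$ in $B_1$.

By the first bound in \eqref{eq:ubar} and interpolation, $\bar u_k\to\bar u$ in $H^\beta H^{-s}$. Also $\bar u_k\to\bar u$ in $L_{6,2}$. The operator $\mathcal B$ does not depend on $k$, so $\Psi_k\to\Psi$ in $H^\beta H^{1-s}$ and in $L_6(H^1)$. Hence all terms in \eqref{eq:defect} and \eqref{eq:pair} converge, except possibly $-2\iint\phi|\DD(u_k)|^2$. This term is upper semicontinuous.
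\end{proof}

\section{Stokes equations near a flat dissipative wall}\label{sec:lin}

\begin{theorem}\label{thm:lin}
Let $u$ solve the Stokes equations in $Q_2^+$, with $u_3=0$ on $\{x_3=0\}$ and $X(2)<\infty$. If $\cD(u,0;\phi)\ge0$ for all $0\le\phi\in C_0^\infty(Q_1)$, then
\[
\|u\|_{L_{\infty,5}(Q^+_{1/4})}\le NX(2).
\]
\end{theorem}

\subsection{The wall operator}
We use the tangential operators
\[
\Lambda=(-\Delta')^{1/2},\qquad \cR=\nabla'\Lambda^{-1},\qquad \cN=-\cR\Div',\qquad \mu=(\partial_t-\Delta')^{1/2},\qquad \cL=\mu+\cN .
\]
The operators $\mu$ and $e^{-x_3\mu}$ are causal. We apply them only to functions that vanish for $t<-1$, on bounded time intervals. They can therefore be estimated by the Fourier--Laplace transform, where $\mu$ has the symbol $(1+i\tau+|\xi|^2)^{1/2}$. Both the real part and the modulus of this symbol are comparable to $1+|\tau|^{1/2}+|\xi|$.

Let $\cH=L_2H^{1/2}\cap H^{1/4}L_2$ on $\R\times\R^2$. With $\rho(t,x')=|t|^{1/2}+|x'|$, an equivalent norm is $\|a\|_{L_2}+[a]$, where
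\[
[a]^2=\iint\frac{|a(z)-a(w)|^2}{\rho(z-w)^5}\,dz\,dw .
\]
Locally in time, $\cL$ maps $\cH$ to $\cH^*$, and the caloric extension $a\mapsto e^{-x_3\mu}a$ maps $\cH$ to $L_2H^1(\R^3_+)$. For $M>0$ and $\xi\in\R^2$, put
\[
m(\xi)=\min\{|\xi|,M\}^3,\qquad F(\xi)=m(\xi)\xi,\qquad \Theta(\xi)=m(\xi)^{1/2}\xi .
\]
The maps $F$ and $\Theta$ are globally Lipschitz.

\begin{lemma}\label{lem:coerc}
Let $a\in\cH$ be $\R^2$-valued and compactly supported, and let $V=e^{-x_3\mu}a$. If $\eta(t)\ge0$ is smooth, nonincreasing, and zero for $t\ge0$, then
\[
\langle\cL a,\eta F(a)\rangle\ge\frac15\iint_{\R^3_+}|\eta'||\Theta(V)|^2+\frac3{200}\iint_{\R^3_+}\eta|\nabla\Theta(V)|^2 .
\]
\end{lemma}

\begin{proof}
If $a_k\to a$ in $\cH$, then $F(a_k)\rightharpoonup F(a)$ in $\cH$. By lower semicontinuity we may therefore assume that $a\in C_0^\infty$.

\emph{Step 1.} Let $W$ be an $\R^2$-valued $H^1$ field on $\R^3_+$. At a point where $W\ne0$, choose a positively oriented orthonormal basis of $\R^2$ with $e_1=W/|W|$. Put
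\[
\mathsf x_i=e_1\cdot\partial_{e_i}\Theta(W),\qquad \mathsf y_i=e_2\cdot\partial_{e_i}\Theta(W),\qquad i=1,2,3.
\]
Where $|W|<M$, the fields $m^{1/2}\nabla W$ and $m^{-1/2}\nabla F(W)$ have the components $(\frac25\mathsf x,\mathsf y)$ and $(\frac85\mathsf x,\mathsf y)$. Where $|W|>M$, both have the components $(\mathsf x,\mathsf y)$. So almost everywhere, with $c_0\in\{\frac{16}{25},1\}$,
\begin{equation}\label{eq:frame}
\nabla W:\nabla F(W)=c_0|\mathsf x|^2+|\mathsf y|^2,\qquad \Div'W\,\Div'F(W)=c_0\mathsf x_1^2+2\mathsf x_1\mathsf y_2+\mathsf y_2^2 .
\end{equation}
Now $F=\nabla\Phi$, where $\Phi(\xi)=\int_0^1m(\lambda\xi)\lambda|\xi|^2d\lambda\ge\frac15|\Theta(\xi)|^2$. Test the heat equation for $V$ with $\eta F(V)$. Since $\mu a=-\partial_3V$ on the wall, \eqref{eq:frame} gives
\begin{equation}\label{eq:heat}
\langle\mu a,\eta F(a)\rangle\ge\frac15\iint|\eta'||\Theta(V)|^2+\frac{16}{25}\iint\eta|\nabla\Theta(V)|^2 .
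\end{equation}

\emph{Step 2.} Fix $t$ and let $W=e^{-x_3(\Lambda+2\cN)}a$. Since $\cN^2=\Lambda\cN=-\nabla'\Div'$, we have $\Delta W+8\nabla'\Div'W=0$. Hence
\[
\langle(\Lambda+2\cN)a,F(a)\rangle=\int_{\R^3_+}\big[\nabla W:\nabla F(W)+8\Div'W\,\Div'F(W)\big].
\]
The Jacobian $\det\nabla'\Theta(W)=\mathsf x_1\mathsf y_2-\mathsf x_2\mathsf y_1$ has zero integral over each horizontal plane. Subtract $\frac85$ times this Jacobian from the integrand. By \eqref{eq:frame}, the result is at least
\[
9\big(\tfrac45\mathsf x_1+\mathsf y_2\big)^2+\big(\tfrac45\mathsf x_2+\mathsf y_1\big)^2\ge0 .
\]
Therefore $\langle\cN a,F(a)\rangle\ge-\frac12\langle\Lambda a,F(a)\rangle$.

\emph{Step 3.} Let $\xi,\tilde\xi\in\R^2$ with $|\tilde\xi|=\lambda|\xi|$ and $0\le\lambda\le1$. Put $\alpha=m(\xi)^{1/2}$ and $\tilde\alpha=m(\tilde\xi)^{1/2}$, so that $\lambda^{3/2}\alpha\le\tilde\alpha\le\alpha$. Then
\[
(F(\xi)-F(\tilde\xi))\cdot(\xi-\tilde\xi)=|\Theta(\xi)-\Theta(\tilde\xi)|^2-(\alpha-\tilde\alpha)^2\,\xi\cdot\tilde\xi\le\tfrac54|\Theta(\xi)-\Theta(\tilde\xi)|^2 .
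\]
This is clear if $\xi\cdot\tilde\xi\ge0$. Otherwise $|\Theta(\xi)-\Theta(\tilde\xi)|\ge\alpha|\xi|$, and we use $\lambda(1-\lambda^{3/2})^2\le\frac9{16}4^{-2/3}<\frac14$.

The form of $\Lambda$ is a positive multiple of the integral of such products of differences against $|x'-y'|^{-3}$. Together with the Dirichlet principle, this gives
\[
\langle\Lambda a,F(a)\rangle\le\tfrac54\langle\Lambda\Theta(a),\Theta(a)\rangle\le\tfrac54\int_{\R^3_+}|\nabla\Theta(V)|^2 .
\]
Combine this with Step 2 and \eqref{eq:heat}, and note that $\frac{16}{25}-\frac58=\frac3{200}$.
\end{proof}

The energy inequality allows only smooth scalar weights. The next lemma shows that the weight $m(a)$ can be used as well.

\begin{lemma}\label{lem:dens}
Let $a\in\cH$, and let $\phi_\eps\ge0$ be the parabolic mollification of $m(a)$. Then $\phi_\eps a\rightharpoonup F(a)$ weakly in $\cH$.
\end{lemma}

\begin{proof}
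The functions $\phi_\eps$ are uniformly bounded and converge almost everywhere, so it suffices to bound $[\phi_\eps a]$. Since $m$ is Lipschitz and is constant outside a disk,
\[
|\xi|\,|m(\tilde\xi)-m(\xi)|\le N(M)|\tilde\xi-\xi| .
\]
Let $A_r(z,w)$ be the average of $|a(y)-a(z)|$ over $\{\rho(y-w)<r\}$, and write $\rho=\rho(z-w)$. Subtracting the constant $m(a(z))$ inside both mollifications, we obtain
\[
|a(z)||\phi_\eps(z)-\phi_\eps(w)|\le N(M)\big[\min\{1,\rho/\eps\}A_{2\eps}(z,z)+1_{\{\rho>\eps\}}A_\eps(z,w)\big].
\]
Square this and integrate against $\rho^{-5}$. The first term contributes at most $N(M)\eps^{-1}\int A_{2\eps}(z,z)^2dz\le N(M)[a]^2$. In the second term $\rho(z-y)\le2\rho$, so it also contributes at most $N(M)[a]^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lin}}
Put $\mathsf X=\|u\|_{L_2H^1(Q_1^+)}+\|\bar u\|_{H^\beta H^{-s}}$. By Lemma \ref{lem:time}, $\mathsf X\le NX(2)$. In Steps 1 and 2 all maps are linear in $u$, and each stated membership comes with a bound $N\mathsf X$. These two steps do not use the energy inequality.

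\emph{Step 1: Ukai's variable.} Let $\chi\in C_0^\infty((-1,0]\times B_{3/4})$ be even in $x_3$ and equal to one on $Q_{1/2}$. On $(-\infty,0)\times\R^3_+$ put
\[
v=\chi u,\qquad U=v'+\cR v_3,\qquad \omega=\curl u .
\]
With $\cR^\perp=(-\cR_2,\cR_1)$, direct computation gives
\begin{align}
\partial_3U&=\partial_3v'+\cR(u\cdot\nabla\chi)+\cN v',\label{eq:U1}\\
(\partial_3-\Lambda)U&=\partial_3v'-\nabla'v_3+\cR^\perp(\partial_1v_2-\partial_2v_1)+\cR(u\cdot\nabla\chi),\label{eq:U2}\\
(\partial_3+\Lambda+1)v_3&=-\Div'U+u\cdot\nabla\chi+v_3.\label{eq:U3}
\end{align}
By \eqref{eq:U2},
\[
(\partial_3-\Lambda-1)U=\mathcal M_1(\chi\omega)+\mathcal M_2(\chi u,u\otimes\nabla\chi),
\]
where the entries of $\mathcal M_1,\mathcal M_2$ are constants and tangential Riesz transforms. The operator on the left is inverted by
\[
Jf(x_3)=-\int_{x_3}^\infty e^{-(y-x_3)(\Lambda+1)}f(y)\,dy .
\]
This operator has the symbol $(i\xi_3-|\xi'|-1)^{-1}$ and uses only values of $f$ above $x_3$. Hence it maps $H^r(\R^3_+)$ to $H^{r+1}(\R^3_+)$ for every $r\in\R$, and it commutes with derivatives.

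Write $U=U_1+U_2$, where $U_1=J\mathcal M_1(\chi\omega)$. Since $\omega$ is caloric,
\[
(\partial_t-\Delta)(\chi\omega)=(\partial_t\chi+\Delta\chi)\omega-2\partial_i(\omega\,\partial_i\chi)\in L_2H^{-1}.
\]
Therefore
\begin{equation}\label{eq:U12}
U_1\in L_2H^1,\qquad f:=(\partial_t-\Delta)U_1\in L_2,\qquad U_2\in L_2H^2\cap H^\beta H^{3/5}.
\end{equation}
In particular $U_1\in L_2H^1\cap H^1H^{-1}\subset H^{1/2}L_2$, and so $U\in H^{1/2}L_2$.

Because $v_3=0$ on the wall, \eqref{eq:U3} holds in all of $\R^3$ for the extensions by zero. The multipliers $\xi_k/(i\xi_3+|\xi'|+1)$ are bounded on $L_2$ and, by Marcinkiewicz's theorem, on $L_5$. Since $v'=U-\cR v_3$, we conclude that $v\in H^{1/2}L_2$ and that, for almost every $t$,
\begin{equation}\label{eq:inv}
\|v\|_{L_5}\le N\big(\|U\|_{L_5}+\|u\|_{L_2(B_1^+)}\big).
\end{equation}

\emph{Step 2: The wall stress.} Repeat Step 1 with a new cutoff $\chi\in C_0^\infty((-\frac14,0]\times B_{1/2})$ that equals one on $Q_{1/4}$. We now know that $u\in H^{1/2}L_2$ on its support, so in addition $U_2\in H^{1/2}H^1$. Interpolation with \eqref{eq:U12} gives $U_2\in H^{\beta'}H^{19/20}\subset L_{\infty,5}$ for some $\beta'>1/2$.

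Let $a$ and $a_2$ be the traces of $U$ and $U_2$ on the wall. Then $a$ is the trace of $\chi u'$, and
\[
a\in\cH,\qquad a_2\in L_2H^{3/2}\cap H^{1/2}H^{1/2}\cap H^{\beta'}H^{9/20}.
\]
We extend $a$ by zero to $t>0$, which preserves $\cH$. Put $V=e^{-x_3\mu}a$. By uniqueness for the heat equation in $L_2H^1_0$,
\[
U-V=W_0+U_2-e^{-x_3\mu}a_2 ,
\]
where $W_0$ solves the heat equation with source $f$ and zero initial and boundary values.

We have $W_0\in L_2H^2\cap L_\infty(H^1)$ and $\mu a_2\in L_2H^{1/2}$. Moreover, $H^{3/5}(\R^2)\subset L_5(\R^2)$ and
\[
\|e^{-x_3\mu}a_2\|_{H^{\beta'}H^{3/5}(\R^2)}\le Nx_3^{-3/20}e^{-x_3/2}\|a_2\|_{H^{\beta'}H^{9/20}},
\]
whose fifth power is integrable in $x_3$. It follows that
\begin{equation}\label{eq:g}
U-V\in L_{\infty,5},\qquad g:=\big[\partial_3(U-V)-\cR(u\cdot\nabla\chi)\big]_{x_3=0}\in L_2H^{1/2}\subset L_{2,4}.
\end{equation}

Suppose first that $u$ is smooth up to the wall. Then \eqref{eq:U1} gives $\chi\,\partial_3u'=g-\cL a$ on the wall. As in \eqref{eq:smooth}, we obtain
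\begin{equation}\label{eq:Dwall}
\cD(u,0;\chi^2\phi)=\langle g-\cL a,\phi a\rangle\qquad\text{for }\phi\in C_0^\infty((-\infty,0)\times\R^2).
\end{equation}
In general, mollify $u$ in $(t,x')$, using only earlier times. The result is a Stokes solution in $Q_1^+$. It is smooth up to the wall, because its normal derivatives are recovered from $\partial_3^2\omega=(\partial_t-\Delta')\omega$, the definition of $\omega$, and $\Div u=0$. The mollifications converge to $u$ in $L_2H^1$, and their $X$ is bounded. By \eqref{eq:ubar}, applied to the differences, they converge in the norm $\mathsf X$. Both sides of \eqref{eq:Dwall} are continuous in this norm, the left side by Lemma \ref{lem:pair}. Hence \eqref{eq:Dwall} holds for $u$.

\emph{Step 3: The $L_5$ estimate.} By hypothesis, \eqref{eq:Dwall} is nonnegative for $\phi\ge0$. Let $\eta\le1$ be as in Lemma \ref{lem:coerc} and zero near $t=0$. Take $\phi=\eta\phi_\eps$, which is allowed since $a$ has compact support. Lemma \ref{lem:dens} gives
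\[
\langle\cL a,\eta F(a)\rangle\le\langle g,\eta F(a)\rangle .
\]
Apply Lemma \ref{lem:coerc} and take the supremum over $\eta$. On the time interval $(-1,0)$ we get
\[
\mathcal E:=\|\Theta(V)\|_{L_{\infty,2}}^2+\|\nabla\Theta(V)\|_{L_2}^2\le N\iint|g||F(a)|<\infty .
\]
Now $|F|\le|\Theta|^{8/5}$, and the trace inequality gives
\[
\|\Theta(a)\|_{L_{32/15}(\R^2)}\le N\|\Theta(V)\|_{L_2}^{7/16}\|\nabla\Theta(V)\|_{L_2}^{9/16}.
\]
By H\"older's inequality,
\[
\mathcal E\le N\|g\|_{L_{2,4}}\|\Theta(a)\|^{8/5}_{L_{16/5,32/15}}\le N\mathsf X\,\mathcal E^{4/5}.
\]
Thus $\mathcal E\le N\mathsf X^5$. Letting $M\to\infty$ gives $\|V\|_{L_{\infty,5}}\le N\mathsf X$. The theorem follows from \eqref{eq:g} and \eqref{eq:inv}. \qed

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

We will use the following interior estimate for a Stokes solution $v$ in $Q_1$:
\begin{equation}\label{eq:intStokes}
\|v\|_{L_\infty(Q_{1/2})}\le N\|v\|_{L_{\infty,2}(Q_1)} .
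\end{equation}
It holds because $\curl v$ is caloric and $-\Delta v=\curl\curl v$. For a boundary ball we write $y=(y',\zeta(y'))$ for points of the wall.

\begin{lemma}\label{lem:step}
There are absolute constants $\theta\in(0,1/2)$ and $\eps_*>0$ with the following property. Let $B_1$ satisfy Assumption \ref{ass} $(\eps_*)$, and let $u$ be suitable in $\hQ_1$ with $K\le\eps_*$ and $X\le\eps_*$. For an interior ball, $X(\theta)\le\theta^{4/5}X$. For a boundary ball,
\[
X(\theta)\le\theta^{1/3}X,\qquad \fint_{|y'|<1/20}X((0,y),\theta)^5\,dy'\le\theta^{39/10}X^5 .
\]
\end{lemma}

\begin{proof}
We first claim that, given $\eta>0$, if $\eps_*$ is small enough then there is a field $v$ on $Q_{1/8}$ with
\begin{equation}\label{eq:approx}
\|1_\Omega u-v\|_{L_2(Q_{1/8})}\le\eta X,\qquad \|v\|_{L_{\infty,q}(Q_{1/8})}\le N_0X .
\end{equation}
Here $q=5$ for a boundary ball, $q=\infty$ for an interior ball, and $N_0$ does not depend on $\eta$.

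Otherwise take counterexamples $u_k$ with $\eps_*=1/k$. The field $u_k/X(u_k)$ is a solution with drift $u_k$, and this drift tends to zero. By Lemma \ref{lem:cpt}, a subsequence converges in $L_2$ to a Stokes solution $\tilde v$ in $Q_1^+$ or $Q_1$. It satisfies $X(\tilde v)\le1$ and $\cD(\tilde v,0;\phi)\ge0$ for $0\le\phi\in C_0^\infty(Q_{1/2})$. By Theorem \ref{thm:lin}, rescaled, or by \eqref{eq:intStokes}, the field $v=X(u_k)\tilde v$ satisfies \eqref{eq:approx} for large $k$. This is a contradiction.

Let $\rho_i=\kappa^i/16$, $\theta=\rho_l$, and $\eta=\theta^3$, with $l$ to be chosen. Let $z=(0,y)$ with $|y'|\le1/20$, or $z=0$ for an interior ball. If $\eps_*$ is small, then $D(z,\rho_i)\le1$ for $i\le l$. By \eqref{eq:approx} and H\"older's inequality,
\[
Z(z,\rho_i)\le\rho_iX+N\|v\|_{L_5(Q_{\rho_i}(z))}.
\]
Hence \eqref{eq:iter} gives
\[
X(z,\theta)\le N\theta^{9/10}X+N\sum_{i<l}(\theta/\rho_i)^{9/10}\|v\|_{L_5(Q_{\rho_i}(z))}.
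\]
For an interior ball, $\|v\|_{L_5(Q_\rho)}\le N\rho X$. For a boundary ball, \eqref{eq:approx} and Fubini's theorem give
\[
\|v\|_{L_5(Q_\rho(z))}\le N\rho^{2/5}X,\qquad \int_{|y'|<1/20}\|v\|^5_{L_5(Q_\rho(0,y))}\,dy'\le N\rho^4X^5 .
\]
We sum the geometric series, using Minkowski's inequality for the average. This gives the three assertions with $N\theta^{9/10}$, $N\theta^{2/5}$ and $N\theta^4$ in place of the stated powers of $\theta$. Since $N$ does not depend on $l$, it remains to take $l$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By scaling we may assume that $z_0=0$ and $R=1$.

\emph{Interior balls.} Iterating Lemma \ref{lem:step} and using \eqref{eq:mono}, we get $X(z,r)\le Nr^{4/5}X$ for $z\in Q_{1/2}$ and $r\le1/2$. Hence
\[
\iint_{Q_r(z)}|u||\nabla u|\le Nr^{18/5}X^2 .
\]
The Oseen kernel is bounded by $N(|x|+\sqrt t)^{-3}$. Summing over dyadic scales shows that the Oseen potential $w$ of $1_{Q_{1/2}}u\cdot\nabla u$ satisfies $|w|\le NX^2$ in $Q_{1/2}$. The field $u+w$ solves the Stokes equations there. So \eqref{eq:intStokes} gives $|u|\le NX$ in $Q_{1/4}$.

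\emph{Boundary balls.} Fix $t\in(-1/100,0)$, and put $r_k=\theta^k/4$ and $X_k(y')=X((t,y),r_k)$. For $|y'|\le1/2$ we have $X_0(y')\le16X$. If $\eps_0$ is small, Lemma \ref{lem:step} applies at each of these points and scales. It gives
\begin{equation}\label{eq:Xk}
X_k(y')\le Nr_k^{1/3}X,\qquad \fint_{|\tilde y'-y'|<r_k/20}X_{k+1}(\tilde y')^5\,d\tilde y'\le\theta^{39/10}X_k(y')^5 .
\end{equation}
Integrate the second inequality over $|y'|<\frac14+r_k$. By Fubini's theorem and induction,
\begin{equation}\label{eq:Ik}
\int_{|y'|<1/4+r_k}X_k(y')^5\,dy'\le Nr_k^{39/10}X^5 .
\end{equation}

Let $x\in\hB_{1/10}$ and $d=x_3-\zeta(x')$, and choose $k$ with $r_{k+1}<2d\le r_k$. The ball $B_{d/2}(x)$ lies in $\hB_{r_k}((x',\zeta(x')))$. So \eqref{eq:mono} gives $X((t,x),d/2)\le NX_k(x')\le N\eps_0$. After decreasing $\eps_0$, the interior case yields, for almost every $(t,x)$,
\[
|u(t,x)|\le Nr_k^{-1}X_k(x').
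\]
With \eqref{eq:Xk}, this is the pointwise bound in the theorem. With \eqref{eq:Ik} and H\"older's inequality, it gives
\[
\int_{\hB_{1/10}}|u(t)|^4dx\le N\sum_kr_k^{-3}\int_{|x'|<1/10}X_k(x')^4dx'\le N\sum_kr_k^{-3+78/25}X^4\le NX^4 . \qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{thm:B} and \ref{thm:C}}\label{sec:BC}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Split $u$ into its mean over $\hB_r(x)$ and the remainder. Poincar\'e's inequality gives
\[
Z(z,\kappa^ir)\le N\kappa^iX(z,r)+N(i)D(z,r).
\]
By \eqref{eq:iter} with $M=1$, there is an absolute $l$ such that
\begin{equation}\label{eq:half}
X(z,\kappa^lr)\le\tfrac12X(z,r)+N_1D(z,r),
\end{equation}
provided that $Kr\le1$ and $D(z,\rho)\le1$ for $\kappa^lr\le\rho\le r$. Let $\eps_1=\min\{1,\eps_0/(4N_1)\}$.

Choose $r_0$ so small that $Kr_0\le\eps_0$, that $B_{r_0}(x_0)$ satisfies Assumption \ref{ass} $(\eps_0)$, and that the integral quantity in the theorem is less than $\eps_1^2$ for $r\le r_0$. Put $\rho=\kappa^{lk}r_0$ and $z_1=(t_0+\rho^2/200,x_0)$. Then $D(z_1,r)\le\eps_1$ for $\rho\le r\le r_0$. By \eqref{eq:mono}, $X(z_1,r_0)$ is bounded as $k\to\infty$. So \eqref{eq:half} gives
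\[
X(z_1,\rho)\le2^{-k}X(z_1,r_0)+2N_1\eps_1\le\eps_0
\]
for large $k$. Theorem \ref{thm:A} applies, and $Q_{\rho/10}(z_1)$ is a neighborhood of $z_0$. Hence $z_0$ is regular.

The regular set is relatively open by definition. The assertion on the measure follows from the covering argument of \cite[Section 6]{CKN}, applied to the integrable function $1_\Omega|\nabla u|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We follow the blow-up scheme of \cite{ESS,S05}. Let $M=\|u\|_{L_{\infty,3}}$. Then Lemma \ref{lem:contr} applies on every small admissible cylinder, and $Z\le NM$. By \eqref{eq:iter} and \eqref{eq:mono},
\begin{equation}\label{eq:typeI}
X(z,r)\le M_1
\end{equation}
for all small boundary cylinders near $z_0$ with top time at most $t_0$. The same holds for interior cylinders, with a larger $M_1$. Indeed, one starts the iteration at the radius $\operatorname{dist}(x,\partial\Omega)$, and this ball lies in a boundary ball of twice the radius.

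If $Z(z_0,r)\to0$, then $X(z_0,r)\to0$ by \eqref{eq:iter}, and Theorem \ref{thm:A} finishes the proof. Suppose instead that $Z(z_0,r_k)\ge c_1>0$ for some $r_k\to0$. Put
\[
u_k(t,x)=r_ku(t_0+r_k^2t,x_0+r_kx),
\]
in coordinates where the tangent plane at $x_0$ is horizontal. By \eqref{eq:typeI} and Lemma \ref{lem:cpt}, a subsequence converges locally in $L_3$ to a field $v\ne0$ on $(-\infty,0)\times\R^3_+$. This field is a suitable weak solution with $K=0$. It satisfies \eqref{eq:typeI} and $\|v\|_{L_{\infty,3}}\le M$. Let $\omega=\curl v$.

\emph{The vorticity vanishes at $t=0$.} For $\varphi\in C_0^\infty(\R^3_+)$, the equation shows that $t\mapsto\int u_k\cdot\curl\varphi$ is Lipschitz with a constant $N(M,\varphi)$. Let $u_*$ be a weak limit in $L_3$ of $u(t)$ along a sequence of admissible times $t\uparrow t_0$. The value of this function at $t=0$ is at most $N(\varphi)\|u_*\|_{L_3(\hB_{N(\varphi)r_k}(x_0))}$, which tends to zero. Hence $|\int\omega(t)\cdot\varphi|\le N(M,\varphi)|t|$.

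\emph{The vorticity vanishes far from the wall.} Fix $T>0$. Since $v\in L_3((-T-2,0)\times\R^3_+)$, we have $Z(z,1)\to0$ as $x_3\to\infty$, uniformly for $-T-1\le t\le0$. By \eqref{eq:iter},
\[
X(z,\kappa^l)\le\kappa^{9l/10}M_1+N(M,l)Z(z,1).
\]
This is at most $\eps_0$ if we first take $l$ large and then $x_3$ large. By Theorem \ref{thm:A} and Serrin's theorem \cite{Se}, $v$ and all its spatial derivatives are bounded in $(-T,0)\times\{x_3>L\}$ for some $L$. In this region
\begin{equation}\label{eq:ineq}
|\partial_t\omega-\Delta\omega|\le C(|\omega|+|\nabla\omega|).
\end{equation}
A bounded solution of \eqref{eq:ineq} in a half-space, with bounded derivatives, that vanishes at the final time is zero \cite[Theorem 5.1]{ESS}. Hence $\omega=0$ in this region.

\emph{The vorticity vanishes everywhere.} By Theorem \ref{thm:B}, for almost every $t\in(-T,0)$ the slice $\{t\}\times\R^3_+$ contains no singular point. Fix such a $t$ and a segment joining a given point to $\{x_3>L\}$. Near this segment and this time, $v$ is smooth in $x$ and \eqref{eq:ineq} holds. Solutions of \eqref{eq:ineq} have the unique continuation property in space \cite[Theorem 4.1]{ESS}. Therefore $\omega(t)=0$ in $\R^3_+$.

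Now $v(t)\in L_3$ is curl-free, divergence-free, and tangent to the wall. Reflect $v'$ evenly and $v_3$ oddly. The result is harmonic and lies in $L_3(\R^3)$, so it is zero. Since $T$ is arbitrary, $v=0$, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:D}}\label{sec:D}

In this section constants may depend on $\Omega$, $T$ and $\|u_0\|_{L_2}$. Let
\[
j_k(t,x,\xi)=\inf_{\tilde\xi}\big\{j(t,x,\tilde\xi)+k|\xi-\tilde\xi|^2\big\}.
\]
Then $j_k$ is convex in $\xi$ and increases to $j$. Its gradient $\sigma_k=\nabla_\xi j_k$ is Lipschitz in $\xi$, and $\sigma_k(\xi)\cdot\xi\ge j_k(\xi)\ge0$. Choose an orthonormal basis of $\mathbb H$ that is orthogonal in $\mathbb V$, and let $J_k$ be the projection onto its first $k$ elements.

Galerkin's method gives $u_k\in L_2(0,T;\mathbb V)$ with $\partial_tu_k\in L_2(0,T;\mathbb V^*)$ and $u_k(0)=u_0$ such that, with $b_k=J_ku_k$,
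\begin{equation}\label{eq:Gal}
\langle\partial_tu_k,\varphi\rangle+\int_\Omega\big[(b_k\cdot\nabla u_k)\cdot\varphi+2\DD(u_k):\DD(\varphi)\big]+\int_{\partial\Omega}\sigma_k(u_k)\cdot\varphi=0\qquad\text{for all }\varphi\in\mathbb V .
\end{equation}
By the energy identity and Korn's inequality, $u_k$ and $b_k$ are bounded in $L_{\infty,2}\cap L_2H^1$, and $\iint j_k(u_k)$ is bounded.

\emph{Time regularity.} Let $A$ be the no-slip Stokes operator in $\Omega$, so that $\|w\|_*=\|A^{-1/2}w\|_{L_2}$. By \cite{MM}, the domain of $A^{s/2}$ is $H^s(\Omega)\cap\mathbb H$. For $w\in\mathbb V$, this fact and (F1) give
\begin{gather*}
\|w\|_{H^{-s}}\le N\|A^{-s/2}w\|_{L_2}\le N\|w\|_*^s\|w\|_{L_2}^{1-s},\\
\|w\|_{L_2}^2\le\|A^{-s/2}w\|_{L_2}\|A^{s/2}w\|_{L_2}\le N\|w\|_*^s\|w\|_{L_2}^{2-2s}\|w\|_{H^1}^s .
\end{gather*}
Hence \eqref{eq:interp} holds in $\Omega$ for $w\in\mathbb V$. The norm $\|\cdot\|_*$ involves only test fields that vanish on the wall, so it does not see $\sigma_k$. As in \eqref{eq:Pu}, we get $\|\delta_hu_k\|_{L_2H^{-s}}\le Nh^{21/40}$ uniformly in $k$. Thus $X(u_k)$ is bounded on each cylinder. A subsequence of $u_k$, and with it $b_k$, converges in $L_3$ and weakly in $L_2H^1$ to some $u$.

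\emph{The local energy inequality.} Let $\phi\ge0$ be as in Lemma \ref{lem:pair}, on a rescaled admissible cylinder. Mollify \eqref{eq:Gal} in time and test it with $\phi u_k^\eps-\mathcal B(\bar u_k^\eps\cdot\nabla\phi)\in\mathbb V$. Letting $\eps\to0$ and using \eqref{eq:pair}, we obtain
\[
\cD(u_k,b_k;\phi)=\iint_{\partial\Omega}\phi\,\sigma_k(u_k)\cdot u_k\ge0 .
\]
By Lemma \ref{lem:cpt} and a partition of unity, $u$ is suitable with $K=0$.

\emph{The wall law.} Test \eqref{eq:Gal} with $\varphi-u_k$ and use $\sigma_k(u_k)\cdot(\varphi-u_k)\le j(\varphi)-j_k(u_k)$. This gives \eqref{eq:VI} for $u_k$, with $b_k$ as the drift and $j_k(u_k)$ in place of $j(u)$. For each fixed $l$, convexity gives $\liminf_k\iint j_k(u_k)\ge\iint j_l(u)$. Let $k\to\infty$ and then $l\to\infty$. Weak lower semicontinuity and monotone convergence yield \eqref{eq:VI} and $\iint j(u)<\infty$. \qed

\appendix
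\section{An unbounded solution}\label{sec:ex}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
Let $\mathcal S(x)=\frac1{8\pi}\big(|x|^{-1}I+|x|^{-3}x\otimes x\big)$ be the Stokeslet. In polar coordinates $(|y|,\vartheta)$ on the plane $\Gamma=\{x_3=0\}$, put
\[
\tau(y)=\eps|y|^{-1-\eps}\ell(\vartheta),\qquad \ell(\vartheta)=e_1-14\sin(2\vartheta)\,e_2,\qquad v(x)=-2\int_\Gamma\mathcal S(x-y)\tau(y)\,dy .
\]
Then $v$ is homogeneous of degree $-\eps$ and solves the steady Stokes equations in $\R^3$ with the force $-2\tau\delta_\Gamma$. For $|x|=1$, the region $|y|<2$ contributes $O(\eps)$ to the integral. So does replacing $\mathcal S(x-y)$ by $\mathcal S(y)$ for $|y|>2$. With $\hat y=(\cos\vartheta,\sin\vartheta,0)$, we find
\[
v(x)=-\frac1{4\pi}\int_0^{2\pi}(I+\hat y\otimes\hat y)\ell\,d\vartheta+O(\eps)=-\frac{3\pi-7\pi}{4\pi}e_1+O(\eps)=e_1+O(\eps).
\]

Since $\tau\in L_{4/3}(\Gamma\cap B_1)$, the force belongs to $H^{-1}(B_1)$. Leray's theorem gives a steady Navier--Stokes solution $u\in H_0^1(B_1)$ with this force, such that $u'$ is even and $u_3$ is odd in $x_3$. The difference $u-v$ solves the Stokes equations with the force $-\Div(u\otimes u)$. Since $u\in L_6$, interior estimates give $u-v\in W^1_{3,\mathrm{loc}}$. Then $u\in L_{8,\mathrm{loc}}$, and so $u-v\in W^1_{4,\mathrm{loc}}$ is locally bounded. Thus
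\[
u(x)=|x|^{-\eps}\big(e_1+O(\eps)\big)+O(1)\qquad\text{as }x\to0 .
\]
For small $\eps$, in a small ball we therefore have $\frac12|x|^{-\eps}\le|u|\le2|x|^{-\eps}$, and $\tau\cdot u\ge\frac12\eps|x|^{-1-2\eps}$ on $\Gamma$. On the tangent plane define
\[
\mathcal A=\frac{\tau\otimes\tau}{\tau\cdot u}+\frac{\eps}{|x|}\,\frac{u^\perp\otimes u^\perp}{|u|^2}.
\]
This tensor is symmetric and positive definite, $|\mathcal A|\le N\eps/|x|$, and $\mathcal Au=\tau$.

By symmetry, the restriction of $u$ to the upper half-ball is a weak solution of \eqref{eq:NS} and \eqref{eq:law} with $\sigma=\tau=\mathcal Au$. Its pressure is in $L_2$, and $Y=0$. Testing with $\phi u$ gives $\cD(u,u;\phi)=\iint_\Gamma\phi\,\tau\cdot u\ge0$ for $\phi\ge0$. Hence $u$ is suitable with $K=0$.
\end{proof}

\end{document}
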